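\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\def\R{\mathbb R}\def\C{\mathbb C}\def\K{\mathbb K}
\def\spt{\operatorname{spt}}\def\tr{\operatorname{tr}}
\def\cur#1{[\![#1]\!]}
\def\pf{\noindent\emph{Proof}: }
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}

\title{\bf A Four-Dimensional Area-Minimizing Oriented Cone with Flat Boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract.} We construct a four-dimensional area-minimizing integral cone in $\R^8$ which is bounded by a $3$-plane of multiplicity one and contains no half-plane with that boundary. Its link is $\R P^3$ minus a ball, and the proof uses an explicit discontinuous calibration. It follows that an oriented area minimizer can have an isolated genuine singularity on a flat piece of its boundary. Among cones whose symmetries act transitively on the boundary sphere, four is the least dimension in which this occurs. We also obtain such cones, with smooth link, in all sufficiently large dimensions.

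\section{Introduction}

Since Allard's work \cite{all} on the boundary behaviour of stationary varifolds, boundary singularities in the oriented Plateau problem have been studied through their tangent cones. When the boundary is smooth and has multiplicity one, these are area-minimizing cones bounded by a linear subspace. R. Hardt and L. Simon \cite{hs} proved that in codimension one the boundary is always regular. In higher codimension, C. De Lellis, G. De Philippis, J. Hirsch and A. Massaccesi \cite{ddhm} proved that the regular boundary points are dense, and they gave singular examples built from holomorphic curves. Two-dimensional boundary tangent cones are described in \cite{hm,dns}. In all these cases the cone contains a half-plane with the given boundary. I. Fleschler \cite{fl} found a different kind of singularity on a boundary of multiplicity two, but its tangent cone is also flat.

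The unoriented theory has other cones. M. Guaraco and D. Parise \cite{gp} recently proved B. White's conjecture that the cone over Lawson's M\"obius band minimizes area modulo two, and J. Bernstein and D. Ketover \cite{bk} constructed many more non-orientable minimal surfaces bounded by a great circle. It is natural to ask whether an \emph{oriented} minimizing cone with flat boundary of multiplicity one must contain a half-plane. We know of no published counterexample.

In this paper we show that the answer is negative already in dimension four. Our main result, Theorem \ref{main}, is that
$$\left\{\left(t\,n,\ b\sqrt{3/2}\,\big(nn^T-\tfrac13I\big)\right):\ n\in S^2,\ t\in\R,\ b\geq0\right\}\subset\R^3\times\R^5$$
is an area-minimizing integral current with boundary $\R^3\times\{0\}$. This cone is $SO(3)$-invariant, and we prove that no three-dimensional cone with an analogous symmetry is a counterexample. We calibrate it using the top eigenline of a symmetric matrix. This device goes back to T. Murdoch's twisted calibration of the Veronese cone \cite{mu}. Our form, however, is untwisted, and it is closed in the sense of distributions on all of $\R^8$.

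The paper is organized as follows. Section 2 contains the definitions and the known cones. In Section 3 we describe a family of minimal cones with flat boundary, and in Section 4 we collect two facts about calibrations. Section 5 rules out symmetric examples in dimension three. In Section 6 we prove the main theorem, apply it to the Plateau problem, and treat large dimensions. The last section lists what remains open.

\section{Minimizing Currents with Boundary}

\subsection{Basic Definitions}

All currents are locally integral. We write $\|T\|$ for the mass measure of $T$. The current $T$ in $\R^N$ is \emph{area-minimizing} if $\|T\|(B)\leq\|T+R\|(B)$ for every ball $B$ and every integral cycle $R$ supported in $B$.

Suppose that $T$ has dimension $m$ and $\partial T=\cur\Gamma$, with $\Gamma$ a smooth submanifold. As in \cite{ddhm}, a point of $\Gamma$ is \emph{regular} if nearby $\spt T$ lies in a smooth $m$-dimensional submanifold $\Xi$ without boundary. In that case $\Gamma$ divides $\Xi$ into two sides, and locally
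\begin{equation}\label{sides}
T=Q\cur{\Xi^+}+(Q-1)\cur{\Xi^-},\qquad Q\geq1 .
\end{equation}
A singular point is of \emph{crossing type} if locally $T=T_1+T_2$, with additive mass measures, $\partial T_1=0$ and $T_2$ regular at the point. Otherwise it is \emph{genuine}.

We shall use two regularity theorems for area-minimizing $T$.
\begin{itemize}
\item[(A)] Away from $\Gamma$ and from a relatively closed set of Hausdorff dimension at most $m-2$, the support is a real analytic minimal submanifold. The multiplicity is constant on each component of this submanifold \cite{alm}.
\item[(B)] The regular points are dense in $\Gamma$ \cite[Theorem 1.6]{ddhm}.
\end{itemize}

\begin{defn}
A \emph{cone with flat boundary} is a dilation-invariant $m$-current $T$ with $\partial T=\cur P$, where $P$ is an $(m-1)$-dimensional linear subspace. It is \emph{exotic} if $\spt T$ contains no half-plane $P+\R_{\geq0}\nu$, $\nu\notin P$. It is \emph{symmetric} if it is invariant under a compact connected group of rotations which preserves $P$ and is transitive on the unit sphere of $P$.
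\end{defn}

\noindent\emph{Remark:} The vertex of an exotic cone is a genuine singular point. Indeed, the tangent cone of a regular summand $T_2$ would give a half-plane in $\spt T$.

\subsection{Known examples}

\noindent{\bf Example 1:} In codimension one a minimizing cone with flat boundary is regular at its vertex \cite{hs}. If $m=2$, it is the sum of a half-plane and finitely many planes \cite{hm,dns}. In neither case is it exotic.

\medskip
\noindent{\bf Example 2:} White's cone $\{(te^{i\theta},be^{2i\theta}):t\in\R,\ b\geq0\}\subset\C^2$ is bounded modulo two by $\C\times\{0\}$, and it minimizes area modulo two \cite{gp}. It contains no half-plane with that boundary, but it is not orientable.

\section{A Family of Minimal Cones}

Let $\K=\R$ or $\C$ and $k\geq3$, with $k$ odd if $\K=\R$. Let $E$ be the space of traceless Hermitian $k\times k$ matrices over $\K$, with $\langle Y,Y'\rangle=\tr YY'$. For a line $\ell\subset\K^k$ spanned by a unit vector $w$, put
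$$\Phi(\ell)=\Phi(w)=\gamma\Big(ww^*-\frac1kI\Big),\qquad \gamma^2=\frac k{k-1}\in\Big(1,\frac32\Big].$$
Then $|\Phi|=1$. Let $L=\{(x,\ell):x\in\ell\}$ be the blow-up of $\K^k$ at the origin. It is orientable: for $\K=\R$ it is $(\R\times S^{k-1})/\pm1$, and $k$ is odd. Define the proper map
$$F:\R\times L\to\K^k\times E,\qquad F(b,x,\ell)=(x,b\,\Phi(\ell)),$$
and set
$$M=F(\R\times L),\qquad C_{\K,k}=F_\#\cur{[0,\infty)\times L},\qquad P=\K^k\times\{0\}.$$
The dimension is $m=k+1$ in the real case and $m=2k+1$ in the complex case. The same formula with $\K=\R$, $k=2$ gives Example 2.

\begin{prop}\label{family}
The set $M\setminus\{0\}$ is an embedded, orientable, real analytic minimal submanifold, and $C_{\K,k}$ is a symmetric exotic cone with flat boundary $P$.

Moreover, let $q,q'\in M$ be unit vectors and let $\nu$ be a unit normal at $q$. Then the shape operator satisfies $|A_\nu|^2\leq22$ in the Hilbert--Schmidt norm, and
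\begin{equation}\label{reach}
|\langle q',\nu\rangle|\leq c_0|q'-q|^2
\end{equation}
with an absolute constant $c_0$.
\end{prop}

\pf If $b\neq0$, the matrix $b\Phi(\ell)$ has exactly one simple eigenvalue, and its eigenline is $\ell$. If $b=0$ and $x\neq0$, then $x$ determines $\ell$. So $F$ is injective away from $F^{-1}(0)$.

Fix $w$. For $e\in w^\perp$ let $w(e)=\cos|e|\,w+\sin|e|\,e/|e|$, and use the parametrization
$$X(a,b,e)=\big(a\,w(e),\ b\,\Phi(w(e))\big),\qquad a\in\K,\ b\in\R .$$
At $e=0$ the first derivatives span the mutually orthogonal spaces
$$\K w\times\{0\},\qquad\{0\}\times\R\Phi(w),\qquad\big\{\big(ae,\ b\gamma(ew^*+we^*)\big):e\in w^\perp\big\}.$$
The last vector has length $\rho|e|$, where $\rho^2=|a|^2+2\gamma^2b^2$. Hence $F$ is an embedding away from $F^{-1}(0)$.

A unit normal $\nu=(\xi,N)$ satisfies $\xi\perp\K w$ and $w^*Nw=0$. So the compression $Z$ of $N$ to $w^\perp$ is traceless, and $|Z|\leq1$. The second derivative of $X$ in the direction $e$ is
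$$\big(-a|e|^2w,\ 2b\gamma(ee^*-|e|^2ww^*)\big),$$
whose $\nu$-component is $2\gamma b\,e^*Ze$. The second derivatives in $(a,b)$ vanish. Therefore $\tr A_\nu=0$.

On the unit sphere we have $\rho\geq1$ and $|b|\leq1$, so the $e$-block contributes at most $8\gamma^2\leq12$ to $|A_\nu|^2$. The mixed derivatives give at most two rows of norm $\leq1$ and one row of norm $\leq\sqrt2\gamma$. Thus $|A_\nu|^2\leq12+2(1+1+3)=22$.

To prove (\ref{reach}), write $q=X(a,b,0)$ and $q'=X(a',b',e)$ with $\theta=|e|\leq\pi/2$. Put $\delta=|q'-q|$. The angle $\chi$ between $\Phi(w)$ and $\Phi(w(e))$ has $\cos\chi=1-\gamma^2\sin^2\theta$, so $\sin^2\chi\geq\frac12\sin^2\theta$. Measuring the distance from $q$ to the subspace $\K w(e)\times\R\Phi(w(e))$, we get
$$\delta^2\geq|a|^2\sin^2\theta+b^2\sin^2\chi\geq\tfrac12\sin^2\theta .$$
It follows that $\theta$, $|a'-a|$ and $|b'-b|$ are all bounded by an absolute multiple of $\delta$. Along the segment from $(a,b,0)$ to $(a',b',e)$, the second derivative of $X$ is then bounded by an absolute multiple of $\delta^2$. Taylor's formula gives (\ref{reach}).

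Finally, $F(0,\cdot):L\to P$ has degree $\pm1$, so $\partial C_{\K,k}=\cur P$ for a suitable orientation of $P$. The cone is invariant under $SO(k)$ or $U(k)$. It is exotic because the part of its support lying over a fixed $Y\neq0$ is at most a $\K$-line. $\Box$

\section{Calibrations with Singularities}

The comass of an $m$-form is the maximum of its values on unit simple $m$-vectors. We need a version of the calibration argument of Harvey and Lawson \cite{hl} which allows discontinuities.

\begin{prop}\label{cal}
Let $S\subset\R^N$ be closed with $\mathcal H^{N-1}(S)=0$. Let $\Psi$ be a smooth closed $m$-form on $\R^N\setminus S$ of comass at most one. If $\|T\|(S)=0$ and $\Psi(\vec T)=1$ holds $\|T\|$-almost everywhere, then $T$ is area-minimizing.
\end{prop}

\pf Cover a compact part of $S$ by small balls with $\sum r_i^{N-1}$ small. This gives Lipschitz cutoffs $\chi_j$ which vanish near that part, tend to $1$ almost everywhere, and have $\int|d\chi_j|\to0$. Since $\Psi$ is bounded, we conclude that $d\Psi=0$ in the sense of distributions on $\R^N$.

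The mollifications $\Psi_\epsilon$ are therefore closed. They have comass at most one and converge to $\Psi$ off $S$. For an integral cycle $R$ supported in a ball $B$, we have $R(\Psi_\epsilon)=0$, and so
$$\|T\|(B)=\lim_{\epsilon\to0}\,(T\llcorner B)(\Psi_\epsilon)=\lim_{\epsilon\to0}\,(T\llcorner B+R)(\Psi_\epsilon)\leq\|T+R\|(B).\qquad\Box$$

The next fact is the torus lemma of Morgan; see \cite{mo,dhm}. We include the short proof.

\begin{prop}\label{torus}
Let $W\subset\R^N$ be a $2$-plane and let $\Psi\in W^*\wedge\Lambda^{m-1}(W^\perp)^*$, $m\geq2$. The comass of $\Psi$ is the largest comass of the contractions $w\lrcorner\Psi$ with unit vectors $w\in W$.
\end{prop}

\pf Apply the singular value decomposition to the projection of an $m$-plane onto $W$. It writes the corresponding unit simple $m$-vector as
$$\zeta=(c_1w_1+s_1g_1)\wedge(c_2w_2+s_2g_2)\wedge\zeta',\qquad c_i^2+s_i^2=1 .$$
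Here $w_i\in W$ and $g_i\in W^\perp$ are unit vectors, and $\zeta'$ is a unit simple $(m-2)$-vector in $W^\perp$. Then
$$\Psi(\zeta)=c_1s_2\Psi(w_1\wedge g_2\wedge\zeta')+s_1c_2\Psi(g_1\wedge w_2\wedge\zeta'),$$
and $|c_1s_2|+|s_1c_2|\leq1$. The reverse inequality is clear. $\Box$

\section{Symmetric Cones of Dimension Three}

Example 2 is a symmetric three-dimensional cone with no half-plane. We show here that orientability excludes this behaviour, in every codimension.

\begin{prop}\label{three}
A three-dimensional symmetric area-minimizing cone with flat boundary is not exotic.
\end{prop}

\pf Let $\Gamma$ be the unit circle of $P$. Choose a circle of symmetries $e^{\theta A}$, normalized so that $A^2=-I$ on $P$. By (B) and symmetry, every point of $P\setminus\{0\}$ is regular. The interior singular set is an invariant cone of dimension at most one, by (A). Hence its points are fixed by the circle.

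Consider the interior regular part of the link. Let $\Sigma$ be the component which meets $\Gamma$ along the side $\Xi^+$ of (\ref{sides}). It is an invariant oriented minimal surface of finite area, with constant multiplicity $Q$.

Near a non-fixed orbit, an invariant surface has a conformal parametrization $u(s,\theta)=e^{\theta A}f(s)$. It is minimal in the sphere exactly when
\begin{equation}\label{ode}
f''+A^2f+\big(|f'|^2+|Af|^2\big)f=0 .
\end{equation}
Solve (\ref{ode}) with $f(0)=f_0\in\Gamma$ and $f'(0)=\nu$, the inward unit conormal of $\Sigma$. The conditions $|f|=1$, $|f'|=|Af|$ and $\langle f',Af\rangle=0$ are preserved, so $f$ exists for all $s$. Also $Af$ never vanishes, since otherwise $f$ would be constant. Thus $f$ never meets the singular set. By uniqueness for (\ref{ode}), $f(s)\in\Sigma$ for $0<s<s_1$, where $s_1\leq\infty$ is the first return time to $\Gamma$.

We claim that there are no finite $0\leq s<s'\leq s_1$ and $\theta_0$ with
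\begin{equation}\label{flip}
f(s')=e^{\theta_0A}f(s),\qquad f'(s')=-e^{\theta_0A}f'(s).
\end{equation}
Otherwise uniqueness gives $u(s+s'-\sigma,\theta)=u(\sigma,\theta+\theta_0)$. The local diffeomorphism $u:(s,s')\times\R\to\Sigma$ would then be invariant under an orientation-reversing map of its connected domain. This is impossible, as $\Sigma$ is oriented.

If $s_1$ were finite, $f$ would reach $\Gamma$ along the side of multiplicity $Q$, which is $\Xi^+$. This gives (\ref{flip}) with $s=0$ and $s'=s_1$. Hence $s_1=\infty$.

Next suppose that $f(s')=e^{\theta_0A}f(s)$ with $0<s<s'$. As (\ref{flip}) is excluded, we have $f'(s')=e^{\theta_0A}f'(s)$. Then $f(s'-s)\in\Gamma$, a contradiction. So distinct values of $s>0$ give distinct orbits. The finite isotropy groups of the circle have bounded order and $\Sigma$ has finite area. Therefore $\int_0^\infty|Af|^2ds<\infty$.

We now use the quartic differential of Calabi \cite{ca}. Put $z=s+i\theta$ and extend the inner product complex bilinearly. Since $u_{z\bar z}$ is a multiple of $u$, and $\langle u,u_{zz}\rangle=\langle u_z,u_{zz}\rangle=0$, the function $\langle u_{zz},u_{zz}\rangle$ is holomorphic. It does not depend on $\theta$, so it is constant. By (\ref{ode}), the norm of
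$$4u_{zz}=e^{\theta A}\big(f''-A^2f-2iAf'\big)$$
is at most a constant times $|Af|$. This tends to zero along a sequence $s\to\infty$, so $\langle u_{zz},u_{zz}\rangle=0$.

At $s=0$ we have $f''=A^2f=-f_0$, and it follows that $A\nu=0$. The solution of (\ref{ode}) is then $f=f_0/\cosh s+\nu\tanh s$. Hence the support contains $P+\R_{\geq0}\nu$. $\Box$

\section{Exotic Minimizing Cones}

\subsection{The four-dimensional case}

Let $C=C_{\R,3}\subset\R^3\times E=\R^8$. Its link is the twisted interval bundle over $\R P^2$, that is, $\R P^3$ minus an open ball.

\begin{theorem}\label{main}
The cone $C$ is area-minimizing. Consequently, four is the least dimension $m\geq2$ of a symmetric exotic area-minimizing cone.
\end{theorem}

\pf The second statement follows from the first, together with Example 1 and Propositions \ref{family} and \ref{three}. We construct a form to which Proposition \ref{cal} applies.

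\medskip
\noindent{\bf Coordinates.} For $Y\in E\setminus\{0\}$ let $b=|Y|$. Write the eigenvalues $\lambda_1\geq\lambda_2\geq\lambda_3$ as
$$\lambda_1=\sqrt{\tfrac23}\,b\cos\phi,\qquad\lambda_{2,3}=\sqrt{\tfrac23}\,b\cos\big(\phi\mp\tfrac{2\pi}3\big),\qquad0\leq\phi\leq\tfrac\pi3 .$$
The set $S=\R^3\times\{\lambda_1=\lambda_2\}$ is closed and has codimension two. It contains $P$, and $S\cap\spt C=P$. Off $S$, the function $\cos\phi$ is smooth, and so is the top unit eigenvector $n$, locally up to sign. The points of $\spt C\setminus P$ have $\phi=0$.

Where $0<\phi<\pi/3$, choose a positively oriented orthonormal eigenframe $e_1=n,e_2,e_3$. Put
$$\xi_i=\langle e_i,dx\rangle\quad(i=1,2,3),\qquad\eta_j=\langle e_j,dn\rangle\quad(j=2,3).$$
Differentiating $Yn=\lambda_1n$ gives $(\lambda_1-\lambda_j)\eta_j=\langle e_j,dY\,n\rangle$, which is a covector of norm $1/\sqrt2$. We have $\sqrt2(\lambda_1-\lambda_j)=b\,m_j$, where
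$$m_2=2\sin\big(\tfrac\pi3-\phi\big),\qquad m_3=2\sin\big(\tfrac\pi3+\phi\big),\qquad\mu:=m_2m_3=4\cos^2\phi-1 .$$
Consequently the covectors
$$u=db,\quad v=b\,d\phi,\quad f_2=b\,m_2\eta_2,\quad f_3=b\,m_3\eta_3,\quad\xi_1,\ \xi_2,\ \xi_3$$
are orthonormal.

\medskip
\noindent{\bf The form.} Put $\psi=3\phi/2$ and
$$G=b^2\mu\,(\cos\psi\;u-\sin\psi\;v),\qquad\kappa=\langle n\times dn,dx\rangle=\eta_2\wedge\xi_3-\eta_3\wedge\xi_2 .$$
The $2$-form $\kappa$ is unchanged when $n$ is replaced by $-n$, so it is smooth on $\R^8\setminus S$. The $1$-form $G$ is smooth there as well, including at $\phi=0$. This is because
$$\cos\psi=(2\cos\phi-1)\sqrt{(1+\cos\phi)/2},\qquad\sin\psi\,d\phi=-\tfrac23\,d\cos\psi .$$
We define the smooth closed $4$-form
\begin{equation}\label{Psi}
\Psi=db\wedge dx_1\wedge dx_2\wedge dx_3-\tfrac12\,d(G\wedge\kappa)\qquad\text{on }\R^8\setminus S .
\end{equation}

To expand it, note that $d\kappa=\langle dn\times dn,dx\rangle=2\,\xi_1\wedge\eta_2\wedge\eta_3$. Also
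$$dG=bD\,u\wedge v,\qquad D=8\sin\phi\cos\phi\cos\psi-\tfrac32\,\mu\sin\psi .$$
Write $c=\cos\phi\in[\frac12,1]$. The identities
$$\mu\sin\phi=\sin3\phi=2\sin\psi\cos\psi,\qquad\sin^2\psi=\tfrac12(1-c)(1+2c)^2$$
give
\begin{equation}\label{D}
D=\Big(\frac{4c\sin^2\phi}{\sin^2\psi}-\frac32\Big)\mu\sin\psi=\Big(\frac12-\frac2{(1+2c)^2}\Big)\mu\sin\psi .
\end{equation}
The last bracket lies in $[0,\frac12]$. Since $\mu=m_2m_3$ and $m_j\leq2$, the coefficients $k_j=D/(2m_j)$ satisfy
\begin{equation}\label{k}
0\leq k_j\leq\tfrac12\sin\psi\qquad(j=2,3).
\end{equation}
With the unit covector $\alpha=\cos\psi\;u-\sin\psi\;v$, we obtain
\begin{equation}\label{expand}
\Psi=u\wedge\xi_1\wedge\xi_2\wedge\xi_3+\alpha\wedge\xi_1\wedge f_2\wedge f_3-u\wedge v\wedge\big(k_2\,f_2\wedge\xi_3-k_3\,f_3\wedge\xi_2\big).
\end{equation}

\medskip
\noindent{\bf The comass.} Each term of (\ref{expand}) has exactly one factor from the plane spanned by $\xi_2,f_2$, and exactly one from the plane spanned by $\xi_3,f_3$. We apply Proposition \ref{torus} twice. It is enough to contract $\Psi$ with the unit vectors dual to $c_j\xi_j+s_jf_j$, $j=2,3$, where $c_j^2+s_j^2=1$. Up to sign, the result is the $2$-form
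$$\beta=(c_2c_3\,u+s_2s_3\,\alpha)\wedge\xi_1-(k_2s_2c_3+k_3c_2s_3)\,u\wedge v .$$
Put $p=|s_2c_3|$ and $q=|c_2s_3|$. Then $c_2^2c_3^2+s_2^2s_3^2=1-p^2-q^2$ and $|c_2c_3s_2s_3|=pq$. Since $\cos\psi\geq0$, the bound (\ref{k}) gives
$$|\beta|^2\leq1-p^2-q^2+2pq\cos\psi+\tfrac14(p+q)^2\sin^2\psi .$$
On the other hand,
$$p^2+q^2-2pq\cos\psi=\frac{1-\cos\psi}2(p+q)^2+\frac{1+\cos\psi}2(p-q)^2\geq\tfrac14(p+q)^2\sin^2\psi .$$
Hence $|\beta|\leq1$. So $\Psi$ has comass at most one where $0<\phi<\pi/3$. By continuity this holds on all of $\R^8\setminus S$.

\medskip
\noindent{\bf Restriction to the cone.} At $\phi=0$ we have $G=3b^2db$, and $dG=0$ by (\ref{D}). There
$$\Psi=db\wedge\xi_1\wedge\big(\xi_2\wedge\xi_3+3b^2\,\eta_2\wedge\eta_3\big),$$
for any positively oriented orthonormal frame $n,e_2,e_3$. In the parametrization $(b,t,n)\mapsto(tn,b\Phi(n))$ we have $\xi_1=dt$ and $\xi_j=t\eta_j$. Thus $\Psi$ pulls back to
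$$(t^2+3b^2)\,db\wedge dt\wedge\eta_2\wedge\eta_3 .$$
The induced metric is $db^2+dt^2+(t^2+3b^2)g_{S^2}$, so this is the volume form of $C$, with the orientation chosen accordingly. Since $\|C\|(S)=\|C\|(P)=0$, Proposition \ref{cal} completes the proof. $\Box$

\medskip
\noindent\emph{Remark 1:} Integrating the volume form gives $\|C\|(B_1)=\pi^2$. So $C$ has density $2$ at the origin, whereas the density at a regular boundary point is never an integer.

\smallskip
\noindent\emph{Remark 2:} No continuous calibration can calibrate $C$. Its value at the origin would be $1$ on all the oriented planes $\R\Phi(n)\oplus P$, which are limits of tangent planes. But a linear functional on $E$ of norm at most one takes the value $1$ on at most one unit vector.

\smallskip
\noindent\emph{Remark 3:} Wedging (\ref{Psi}) with the volume form of $\R^{m-4}$ shows that $C\times\R^{m-4}$ is area-minimizing. Exotic minimizing cones therefore exist in every dimension $m\geq4$.

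\bigskip
\noindent{\bf The Plateau Problem}

\smallskip
The singularity of $C$ also occurs for a closed smooth boundary.

\begin{cor}
There is a smoothly embedded $\Gamma\cong\R P^3$ in $\R^8$ which bounds a unique area-minimizing integral current. This current is a smooth manifold with boundary, except at one point of $\Gamma$. Near that point $\Gamma$ is flat, and the singularity is genuine.
\end{cor}

\pf Choose a compact convex domain $\Delta\subset\{(t,b):b\geq0\}$ with smooth boundary. We require that it be symmetric under $t\mapsto-t$ and meet $\{b=0\}$ in $[-1,1]\times\{0\}$. Let $T$ be the restriction of $C$ to $\{(|x|,|Y|)\in\Delta\}$.

Then $\partial T=\cur\Gamma$, where $\Gamma$ is the unit ball of $P$ joined smoothly to a twisted interval bundle over $\R P^2$. So $\Gamma\cong\R P^3$. The current $T$ is area-minimizing and equals $C$ near the origin. Elsewhere it is a smooth domain in the manifold $M\setminus\{0\}$.

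Let $T'$ be another minimizer with the same boundary, and put $C'=C-T+T'$. Then $C'$ equals $C$ outside a compact set and has no more mass than $C$ in large balls. It is therefore area-minimizing, with the same mass as $C$ in large balls.

The set $\Sigma=\spt C\setminus P$ is a connected real analytic $4$-manifold. By (A), it remains connected when the interior singular points of $C'$ are removed. Analytic continuation from infinity gives $\Sigma\subset\spt C'$. Hence $\|C'\|\geq\|C\|$, and equality holds by comparing masses. So $C'-C$ is a compactly supported cycle carried by $\Sigma$. It vanishes by the constancy theorem, and $T'=T$. $\Box$

\subsection{The high-dimensional case}

The cylinders of Remark 3 have singular links. In large dimensions there are also examples with smooth link. We use the following consequence of Lawlor's curvature criterion and of his estimate for the vanishing angle \cite[Theorem 1.3.5 and Proposition 1.4.2]{la}.

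\begin{quote}
\emph{For all $\Lambda,\tau>0$ there is an $m_0$ with the following property. Let $\Sigma$ be a closed, connected, oriented, embedded minimal submanifold of a unit sphere, of dimension $m-1$ with $m\geq m_0$. Suppose that $|A_\nu|\leq\Lambda$ for every unit normal $\nu$, and that no geodesic of length less than $\tau$ which leaves $\Sigma$ orthogonally meets $\Sigma$ again. Then the cone over $\Sigma$ is area-minimizing.}
\end{quote}

\begin{theorem}
For every sufficiently large $m$ there is an $m$-dimensional symmetric exotic area-minimizing cone whose link is a smooth connected manifold with boundary.
\end{theorem}

\pf Take $\K=\R$ and $k=m-1$ if $m$ is even. Take $\K=\C$ and $k=(m-1)/2$ if $m$ is odd. Let $\Sigma$ be the link of $M$. By Proposition \ref{family} it is closed, connected, orientable, embedded and minimal, with $|A_\nu|^2\leq22$.

Suppose that $q'=q\cos t+\nu\sin t$ lies on $\Sigma$, with $0<t<\pi$. Then (\ref{reach}) gives $\sin t\leq2c_0(1-\cos t)$, that is, $\tan(t/2)\geq1/(2c_0)$. Both bounds are independent of $m$. Hence $F_\#\cur{\R\times L}$ is area-minimizing for large $m$.

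The current $C_{\K,k}$ is the restriction of this one to the half $b\geq0$, so it is area-minimizing too. The remaining assertions are in Proposition \ref{family}. $\Box$

\section{Concluding remarks}

We end with two questions which the methods above do not settle.

The first is whether an exotic minimizing cone exists in dimension three. By Proposition \ref{three} it could not be symmetric. A negative answer would make Theorem \ref{main} sharp in dimension with no symmetry assumption.

The second is whether all the cones $C_{\K,k}$ are area-minimizing. We have proved this for the smallest member of the family and for all but finitely many of the others, without an explicit threshold.

\end{document}
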